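\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amssymb}
\addtocounter{section}{-1}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmAp}{Theorem A$'$}
\newtheorem*{CorB}{Corollary B}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}[1]{\mathbf{P}^{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\hX}{\widehat{X}}
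\newcommand{\hL}{\widehat{L}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
\newcommand{\ov}{\overline}
\newcommand{\nun}{\mathrm{nu}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{The essential dimension of iterates of polarized endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a polarized endomorphism $f$ of a rationally connected complex
projective manifold $X$, for instance any self-map of $\PP{N}$ of degree
at least two, we prove that $f^n$ has essential dimension $\dim X$ for
all large $n$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In 1997 Buhler and Reichstein~\cite{BR} introduced an invariant that
counts the parameters needed to solve an algebraic equation. In geometric
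terms, the \emph{essential dimension} $\ed(f)$ of a generically finite
dominant map $f:X'\to X$ is the least $r$ such that $f$ is birational to
the pull-back of a map between varieties of dimension $r$. One calls $f$
\emph{incompressible} if $\ed(f)=\dim X$.

Koll\'ar and Zhuang proved Brosnan's conjecture that multiplication by
an integer $m\ge2$ on a complex abelian variety is incompressible. They
asked~\cite[Question~19]{KZ} whether the same holds for every
\emph{polarized} endomorphism, that is, every morphism $f:X\to X$ with
$f^*H\sim qH$ for an ample divisor $H$ and an integer $q\ge2$. Luo,
Oguiso and Zhang~\cite{LOZ} found counterexamples on abelian varieties,
and obtained a positive result there by passing to an iterate. The
sequence $\ed(f^n)$ is nondecreasing, and the problem becomes whether it
reaches $\dim X$.

We solve this problem for rationally connected manifolds.

\begin{ThmA}
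Let $X$ be a smooth, rationally connected, complex projective variety and
let $f:X\to X$ be a polarized endomorphism. Then
\begin{equation*}
  \ed(f^n)=\dim X\quad\text{for all sufficiently large $n$}.
\end{equation*}
\end{ThmA}

For projective space the result can be phrased in classical terms.

\begin{CorB}
Let $f:\PP{N}\to\PP{N}$ be holomorphic of degree at least two, and let
$n$ be large. Then there are no rational functions
$u_1(y),\dots,u_{N-1}(y)$ such that a solution $x$ of $f^n(x)=y$ is a
rational function of $y$ and of algebraic functions of
$u_1,\dots,u_{N-1}$.
\end{CorB}

The proof gives a lower bound on every projective manifold.

\begin{ThmAp}
Let $f$ be a polarized endomorphism of a smooth complex projective
variety $X$, and let $X\dashrightarrow Y$ be the maximal rationally
connected fibration. Then $\ed(f^n)\ge\dim X-\dim Y$ for all sufficiently
large $n$.
\end{ThmAp}

Theorem~A fails for rational surfaces with quotient singularities, and it
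fails if $f^*H-H$ is only assumed ample; see Section~\ref{examples}. The
proof does not say how large $n$ must be. In particular it does not
decide whether $f$ itself is incompressible when $X$ is a rationally
connected manifold.

Earlier results mostly concern Galois coverings. The power maps of toric
varieties are incompressible by the fixed point method of Reichstein and
Youssin~\cite{RY}. Farb, Kisin and Wolfson~\cite{FKW} treated
multiplication by large primes on abelian varieties before the general
case was proved in~\cite{KZ}. The theorem of~\cite{LOZ} states that a
polarized endomorphism of an abelian variety has an incompressible
iterate if every subtorus is preperiodic up to translation. Closest to
Theorem~A are the work of Luo and Zhang~\cite{LZ} on Galois endomorphisms
of $\PP{N}$, and that of Fang, Luo and Zhang~\cite{FLZ} on Galois
endomorphisms of large degree of birationally ruled surfaces. To our
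knowledge, without the Galois assumption Theorem~A is new already for
$\PP{2}$.

The proof starts as in~\cite{KZ}. If $f^n$ is compressible, its Galois
group acts faithfully on a variety of smaller dimension, and we take the
maximal rationally connected fibration of that variety. This gives a
foliation of $X$ with algebraic leaves, of some dimension $k\ge1$. By the
Jordan property of Prokhorov and Shramov~\cite{PS}, which was applied to
essential dimension by Reichstein~\cite{Re}, the monodromy of $f^n$ along
a leaf is, up to bounded index, abelian with $k-1$ generators. Two things
then have to be shown.

The first is that the foliation can be chosen independent of $n$. Its
degree stays bounded under many pull-backs by $f$ and hence, by
semicontinuity, under all of them. This makes its tangent sheaf nef on
very general rational curves. Sliding such curves along the leaves, we
find that the leaves carry no holomorphic $1$-forms, and this makes the
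foliation rigid.

The second is that a fixed leaf cannot have such small monodromy for all
$n$. The class $H$ becomes infinitely divisible in the tower of preimages
of the leaf. A cup product argument shows that an abelian tower with this
property needs at least $k$ generators.

In Section~\ref{background} we pass from compressions to foliations.
Their behavior under iteration is studied in Section~\ref{degrees}.
Sections~\ref{leaves} and~\ref{finite} establish rigidity, and
Section~\ref{towers}, which is independent of the others, deals with
abelian towers. The main results are proved in Section~\ref{proofmain},
and Section~\ref{examples} contains examples.

\section{Background and reduction}\label{background}

Until Section~\ref{examples}, $X$ is a smooth complex projective variety
of dimension $N\ge1$, the divisor $H$ is very ample, and $f^*H\sim qH$
with $q\ge2$. Thus $f$ is finite and flat, of degree $q^N$.

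\subsection{Rationally connected fibrations}

All fields contain $\C$, and transcendence degrees are taken over $\C$. A
finitely generated field is \emph{non-uniruled} if its models are not
uniruled. This includes $\C$ itself. For a finitely generated field $M$,
let $M^\nun\subset M$ be the function field of the base of the maximal
rationally connected fibration. We use two standard facts
(\cite[IV.5]{Ko1}, \cite{GHS}).
\begin{itemize}
\item[(R1)] $M^\nun$ is non-uniruled and algebraically closed in $M$, and
the geometric generic fiber of the fibration is rationally connected.
\item[(R2)] Every non-uniruled subfield of $M$ is contained in $M^\nun$.
\end{itemize}
By (R2), $M^\nun$ is stable under the $\C$-automorphisms of $M$, and
$M_1\subset M$ implies $M_1^\nun\subset M^\nun$. We also recall that a
dominant rational map from a smooth projective variety to a non-uniruled
one is \emph{almost holomorphic}: its general fibers miss the
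indeterminacy locus~\cite[VI.1.9]{Ko1}.

\begin{Thm}[\cite{PS,Bi}]\label{jordan}
There is a constant $J=J(N)$ with the following property. Let $\Gamma$ be
a finite group of birational automorphisms of a rationally connected
variety of dimension $t\le N$ over an algebraically closed field of
characteristic zero. Then $\Gamma$ has an abelian subgroup of index at
most $J$ generated by at most $t$ elements.
\end{Thm}

Indeed, $\Gamma$ acts on a smooth projective model. By
\cite[Theorem~4.2]{PS}, whose boundedness hypothesis is proved
in~\cite{Bi}, a subgroup of bounded index has a fixed point. That subgroup
embeds in $\mathrm{GL}_t$, so Jordan's theorem gives a diagonalizable
subgroup of bounded index.

\subsection{Compressions}

Fix an algebraic closure $\ov K$ of $K=\C(X)$. For a subfield $E$, write
$\ov E$ for its algebraic closure in $\ov K$. Extend $f^*:K\to K$ to an
automorphism $\tau$ of $\ov K$, and put $K_n=\tau^{-n}K$. Then
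$K=K_0\subset K_1\subset\cdots$, and $K_n/K$ is the extension defined by
$f^n$. Let $\hK_n$ be its Galois closure and $G_n=\Gal(\hK_n/K)$. By (R2)
we have $\tau K^\nun\subset K^\nun$, and so
$\tau\ov{K^\nun}=\ov{K^\nun}$.

\begin{Def}
A subfield $E\subset K$ is \emph{$n$-admissible} if
\begin{equation*}
  \trdeg E<N,\qquad K^\nun\subset\ov E,\qquad K_n\subset K\ov E.
\end{equation*}
\end{Def}

An $n$-admissible field is $n'$-admissible for all $n'\le n$. If
$\ed(f^n)=r$, then $K_n\subset K\ov{E}$ for some $E\subset K$ with
$\trdeg E\le r$. If moreover $r<N-\dim Y$, then $EK^\nun$ is
$n$-admissible. So our goal is to show that there are no $n$-admissible
fields for large $n$.

For any subfield $B\subset K$ set
\begin{equation*}
  \Gamma_n(B)=\Gal(\hK_n\ov B/K\ov B)\subset G_n .
\end{equation*}

\begin{Prop}\label{reduction}
Assume that $n$-admissible fields exist for every $n$. Then there are
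integers $m,k\ge1$ such that, for every $n\ge m$, there is a field $B$
with $K^\nun\subset B\subset K$, algebraically closed in $K$ and of
transcendence degree $N-k$, satisfying:
\begin{itemize}
\item[(i)] $\hK_m\cap\tau^j\ov B$ is non-uniruled for $0\le j\le n-m$;
\item[(ii)] $\Gamma_n(B)$ has an abelian subgroup of index at most $J$
generated by at most $k-1$ elements.
\end{itemize}
\end{Prop}

\begin{proof}
Let $E$ be $n$-admissible and put $M=\hK_n\cap\ov E$. The extension
$K\ov E/K$ is Galois, so it contains $\hK_n$. Restriction identifies its
group with $\Gal(\ov E/K\cap\ov E)$. Hence $\hK_n=KM$, and $G_n$ acts
faithfully on $M$. Let $s(n)$ be the minimum of $\trdeg M^\nun$ over all
$n$-admissible fields $E$.

Suppose $j\ge0$ and $j+m\le n$. Since
\begin{equation*}
  K_m\subset K_{n-j}=\tau^jK_n\subset K\cdot\tau^j\ov E,
\end{equation*}
the field $\tau^jE\subset K$ is $m$-admissible. The field $\tau^j\hK_n$
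contains $K_m$ and is Galois over $\tau^jK\subset K$, so it contains
$\hK_m$. Setting $M_j=\hK_m\cap\tau^j\ov E$, we get
$M_j\subset\tau^jM$, and therefore
\begin{equation}\label{incl}
  M_j^\nun\subset\tau^jM^\nun .
\end{equation}
The case $j=0$ shows that $s(n)$ is nondecreasing. As $s(n)<N$, we can
choose $m$ and $k\ge1$ so that $s(n)=N-k$ for all $n\ge m$.

Now fix $n\ge m$ and take $E$ realizing $s(n)$. Put
$B=K\cap\ov{M^\nun}$. Since $M^\nun$ is $G_n$-stable, it is algebraic over
$M^\nun\cap K$, and so $\ov B=\ov{M^\nun}$. We have $K^\nun\subset M$, so
$K^\nun\subset B$ by (R2).

The left side of~\eqref{incl} has transcendence degree at least
$s(m)=N-k$, and the right side has transcendence degree $N-k$. Thus
$\ov{M_j^\nun}=\tau^j\ov B$. It follows that $\hK_m\cap\tau^j\ov B$ is the
algebraic closure of $M_j^\nun$ in $M_j$, which is $M_j^\nun$. This
proves~(i).

Finally, $\Gamma_n(B)$ acts faithfully on $M\ov B$ and fixes $\ov B$. By
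(R1), $M\ov B$ is the function field of a rationally connected variety
over $\ov B$, of dimension $\trdeg E-(N-k)\le k-1$. So (ii) follows from
Theorem~\ref{jordan}.
\end{proof}

\section{Degrees of foliations}\label{degrees}

For a coherent sheaf $\cF$ on $X$ let $\deg\cF=c_1(\cF)\cdot H^{N-1}$.
Then $\deg f^*\cF=q\deg\cF$. If $\cG\subset T_X$ is a saturated subsheaf,
$\Sing\cG$ denotes the locus where $T_X/\cG$ is not locally free. It has
codimension at least two. The pull-back of $\cG$ by $f^j$ is the saturated
subsheaf
\begin{equation*}
  f^{-j}\cG=\ker\bigl(T_X\xrightarrow{Df^j}f^{j*}(T_X/\cG)\bigr).
\end{equation*}

A subfield $B\subset K$ defines a foliation $\cG_B$, the sheaf of vector
fields that annihilate $B$. We have $f^{-j}\cG_B=\cG_{\tau^jB}$. If $B$ is
algebraically closed in $K$, then $\cG_B$ determines $B$, and the general
fibers of the map from $X$ to a model of $B$ are irreducible. We call them
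the general \emph{leaves}.

We shall use Grothendieck's lemma~\cite[Lemma~1.7.9]{HL}: on a polarized
projective manifold, the saturated subsheaves of a fixed vector bundle
whose degrees are bounded from below form a bounded family.

\subsection{A lower bound}

Fix $m\ge1$ and write $G=G_m$. Let $\hX$ be a smooth projective model of
$\hK_m$ on which $G$ acts, with a morphism $\rho:\hX\to X$. For
$B\subset K$ let $\hG_B\subset T_{\hX}$ be the sheaf of vector fields that
annihilate $B$.

\begin{Lemma}\label{lower}
There is a constant $C=C(f,m)$ such that the following holds for every
subfield $B\subset K$ with $\hK_m\cap\ov B$ non-uniruled. The class
$c_1(\hG_B)-c_1(T_{\hX})$ is pseudo-effective, and $\deg\cG_B\ge-C$.
\end{Lemma}

\begin{proof}
Let $\phi:\hX\dashrightarrow Z$ be the map to a smooth projective model of
$\hK_m\cap\ov B$. It is defined outside a set of codimension two, and
$D\phi:T_{\hX}/\hG_B\to\phi^*T_Z$ is generically an isomorphism. Hence
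$c_1(\hG_B)-c_1(T_{\hX})$ is the sum of $\phi^*K_Z$ and an effective
class. As $Z$ is not uniruled, $K_Z$ is
pseudo-effective~\cite[Corollary~0.3]{BDPP}. This gives the first
assertion.

Over $X\setminus\Sing\cG_B$ we have the map $D\rho:\hG_B\to\rho^*\cG_B$,
again generically an isomorphism. So $\rho^*c_1(\cG_B)-c_1(\hG_B)$ is
effective up to divisors contracted by $\rho$. Intersecting with
$(\rho^*H)^{N-1}$ we get
\begin{equation*}
  |G|\deg\cG_B\ \ge\ c_1(\hG_B)\cdot(\rho^*H)^{N-1}
  \ \ge\ c_1(T_{\hX})\cdot(\rho^*H)^{N-1}. \qedhere
\end{equation*}
\end{proof}

\subsection{Semicontinuity}

The degree of $f^{-j}\cG$ is governed by the vanishing of the Jacobian of
$f^j$ in the directions normal to $\cG$. Favre and Jonsson~\cite{FJ} use
the Zariski semicontinuity of the vanishing order of the Jacobian, as a
function of the point, to obtain bounds valid for all iterates. Here the
variable is the subsheaf.

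\begin{Prop}\label{noether}
For every $C$ there is an integer $n_0$ with the following property. If
$\cG\subset T_X$ is saturated and $\deg f^{-j}\cG\ge-C$ for
$0\le j\le n_0$, then $\deg f^{-j}\cG\ge-C$ for all $j\ge0$.
\end{Prop}

\begin{proof}
By Grothendieck's lemma, the saturated subsheaves of degree at least $-C$
are the points $s\mapsto\cG_s$ of an open subscheme $S$, of finite type,
of the Quot scheme of $T_X$. Let $\cQ$ be the universal quotient on
$X\times S$, and let $\cC_j$ be the cokernel of the map
$\mathrm{pr}_1^*T_X\to(f^j\times\mathrm{id})^*\cQ$ induced by $Df^j$.
Cokernels commute with restriction to fibers, so
\begin{equation*}
  \deg f^{-j}\cG_s=\deg T_X-q^j\deg\cQ_s+\deg(\cC_j)_s .
\end{equation*}
By flatness, $\deg\cQ_s$ is locally constant. Each $(\cC_j)_s$ is a
torsion sheaf, so its degree is $(N-1)!$ times the coefficient of
$t^{N-1}$ in its Hilbert polynomial. The fibers of a coherent sheaf have
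finitely many Hilbert polynomials, and these are upper semicontinuous when
ordered by their values at large $t$~\cite[Lecture~8]{Mu}. Therefore
\begin{equation*}
  S_n=\{s\in S:\ \deg f^{-j}\cG_s\ge-C\ \text{for}\ 0\le j\le n\}
\end{equation*}
is Zariski closed. This decreasing sequence of closed sets is stationary.
\end{proof}

\subsection{Positivity on rational curves}

Let $P\subset X$ be the union of the sets of critical values of all the
iterates of $f$. It is a countable union of proper subvarieties.

\begin{Prop}\label{nef}
Let $\cG\subset T_X$ be saturated, with $\inf_j\deg f^{-j}\cG>-\infty$.
Then $g^*\cG$ is nef for every morphism $g:\PP{1}\to X\setminus\Sing\cG$
whose image is not contained in $P$.
\end{Prop}

\begin{proof}
The sheaves $f^{-j}\cG$ form a bounded family. So there is an integer $c$
such that $(f^{-j}\cG)(cH)$ is globally generated for all $j$.

Let $\cO(a)$ be a quotient line bundle of $g^*\cG$. Given $j$, choose a
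smooth projective curve $D$, a finite map $\nu:D\to\PP{1}$ and a map
$g':D\to X$ with $f^j\circ g'=g\circ\nu$. The map
$Df^j:f^{-j}\cG\to f^{j*}\cG$ is an isomorphism wherever $f^j$ is \'etale,
in particular at the general point of $g'(D)$. We thus obtain a nonzero
map $g'^*\cO(-cH)\to\nu^*\cO(a)$. Since
$\deg g'^*H=q^{-j}\deg\nu\,\deg g^*H$, this gives
\begin{equation*}
  a\ge-c\,q^{-j}\deg g^*H .
\end{equation*}
Letting $j\to\infty$ we get $a\ge0$.
\end{proof}

\section{The irregularity of the leaves}\label{leaves}

This is where the rational curves on $X$ enter.

\begin{Thm}\label{regular}
Let $K^\nun\subset B\subset K$, with $B$ algebraically closed in $K$, and
assume that $\inf_j\deg f^{-j}\cG_B>-\infty$. Then a smooth projective
model of a general leaf of $\cG_B$ has no nonzero holomorphic $1$-form.
\end{Thm}

Write $\cG=\cG_B$. Let $R$ be a very general fiber of the almost
holomorphic map $X\dashrightarrow Y$; in the setting of Theorem~A, $R=X$.
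Then $R$ is smooth, projective and rationally connected, $R\not\subset P$,
and $R\cap\Sing\cG$ has codimension at least two in $R$. Since
$K^\nun\subset B$, the sheaf $\cG$ restricts to a regular foliation on
$R\setminus\Sing\cG$. The leaves through general points of $R$ are the
general fibers of a dominant map $\pi:R\dashrightarrow W$, and it suffices
to prove the theorem for these.

Choose a birational morphism $\widetilde R\to R$, with $\widetilde R$
smooth and projective, such that $\pi$ lifts to a morphism
$\widetilde\pi:\widetilde R\to W$. Let $W_0\subset W$ be a smooth dense
open set over which $\widetilde\pi$ is smooth, and let
$\cV=R^1\widetilde\pi_*\Z$, a local system on $W_0$. Fix a dense Zariski
open set $U\subset R$ over which $\widetilde R\to R$ is an isomorphism and
such that $\pi(U)\subset W_0$.

The theorem rests on the following lemma.

\begin{Lemma}\label{slide}
Let $g:\PP{1}\to R\setminus\Sing\cG$ be a morphism such that $g^*\cG$ is
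nef and $D=g^{-1}(U)$ is nonempty. Then the local system
$(\pi\circ g)^*\cV$ on $D$ is constant.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{regular}]
By a theorem of Koll\'ar~\cite[Theorem~1.1]{Ko2} there is a morphism
$g:\PP{1}\to R$, with $g^*T_R$ ample, such that
$\pi_1(g^{-1}U)\to\pi_1(U)$ is onto. We only need this after profinite
completion. The property persists under small deformations of $g$, since
it is witnessed by finitely many loops.

A general deformation of $g$ avoids any given set of codimension
two~\cite[II.3.7]{Ko1}, and a very general one is not contained in $P$. So
we may assume that Proposition~\ref{nef} applies to $g$. By
Lemma~\ref{slide}, $\cV$ has trivial monodromy along $g^{-1}U$. The map
$\pi_1(U)\to\pi_1(W_0)$ is onto, because $\widetilde\pi$ has connected
fibers. Hence the monodromy of $\cV$ is trivial modulo every integer, and
$\cV$ is constant.

By Deligne's theorem of the fixed part~\cite[Th\'eor\`eme~4.1.1]{De},
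every monodromy invariant rational class on a smooth fiber $L$ of
$\widetilde\pi$ is the restriction of a class on $\widetilde R$. So
$H^1(\widetilde R,\Q)\to H^1(L,\Q)$ is onto. The first group vanishes,
as $\widetilde R$ is rationally connected.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{slide}]
We deform $g$ along the leaves, using the graph construction
of~\cite{BM}. Cover $g(\PP{1})$ by open subsets of $R$ on which the
foliation is given by submersions $\psi_\alpha$. Near the graph of $g$,
the sets
\begin{equation*}
  \{(z,x)\in\PP{1}\times R:\ \psi_\alpha(x)=\psi_\alpha(g(z))\}
\end{equation*}
glue to a complex manifold. It contains the graph as a compact curve with
normal bundle $g^*\cG$. This bundle is nef on $\PP{1}$, so it is globally
generated and has $H^1=0$. By Kodaira's theorem~\cite{Kod} the graph moves
in a smooth family with tangent space $H^0(\PP{1},g^*\cG)$.

The nearby members are graphs of morphisms $g_t:\PP{1}\to R$ such that
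$\pi\circ g_t=\pi\circ g$ as rational maps. Write $L_z$ for the fiber of
$\widetilde\pi$ over $\pi(g(z))$, and fix $z_0\in D$. By global
generation, the points $g_t(z_0)$ fill a neighborhood of $g(z_0)$ in
$L_{z_0}$.

Each $g_t$ lifts to $\widetilde R$, and so defines an algebraic section of
the smooth projective family $(L_z)_{z\in D}$. Let $\cA\to D$ be the
relative Albanese variety of this family, with the Albanese map normalized
to send $g$ to zero. Then $g_t$ gives a section $\sigma_t$ of $\cA$.

By the Lang--N\'eron theorem~\cite{LN} there is a complex abelian variety
$A_0$ with a homomorphism $A_0\times D\to\cA$ such that the group of
sections of $\cA$ is finitely generated modulo the image of $A_0$. The
points $\sigma_t(z_0)$ therefore lie in countably many cosets of the image
$A_1\subset\cA_{z_0}$ of $A_0$. So the map $L_{z_0}\to\cA_{z_0}/A_1$ takes
countably many values on a nonempty open set, and is constant. Since
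$L_{z_0}$ generates its Albanese variety, $A_1=\cA_{z_0}$. Thus
$(\pi\circ g)^*\cV$ embeds in the constant local system $H^1(A_0,\Z)$.
\end{proof}

\section{Finiteness of non-uniruled quotients}\label{finite}

We keep the notation $m$, $G$, $\hX$ of Section~\ref{degrees}.

\begin{Prop}\label{rigid}
There are only finitely many subfields $B$, algebraically closed in $K$,
such that $\hK_m\cap\ov B$ is non-uniruled and a smooth projective model
of a general leaf of $\cG_B$ has no nonzero holomorphic $1$-form.
\end{Prop}

\begin{proof}
Fix a $G$-invariant polarization of $\hX$. By Lemma~\ref{lower} the
sheaves $\hG_B$ have degree at least $\deg T_{\hX}$, so they form a
bounded family. They are $G$-invariant. Hence they are points of a scheme
of finite type, namely the $G$-fixed subscheme of finitely many components
of the Quot scheme of $T_{\hX}$. Its tangent space at $\hG_B$ is
\begin{equation*}
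  \Hom(\hG_B,T_{\hX}/\hG_B)^G .
\end{equation*}
We show that this space is zero. The points $\hG_B$ are then isolated, so
there are finitely many of them, and each determines $B$.

Let $\phi:\hX\dashrightarrow Z$ be as in Lemma~\ref{lower}. As $Z$ is not
uniruled, $\phi$ is almost holomorphic. A general fiber
$\hL=\phi^{-1}(z)$ is thus a connected compact submanifold, along which
\begin{equation*}
  \hG_B|_{\hL}=T_{\hL},\qquad
  (T_{\hX}/\hG_B)|_{\hL}=\cO_{\hL}\otimes T_zZ .
\end{equation*}
The subgroup $\Gamma=\Gamma_m(B)$ of $G$ acts trivially on $Z$, so it
preserves $\hL$ and acts trivially on $T_zZ$. A $G$-invariant homomorphism
$\theta$ therefore restricts to an element of
$H^0(\hL,\Omega^1)^{\Gamma}\otimes T_zZ$.

Now $\hL/\Gamma$ is birational to a general leaf of $\cG_B$, because
$(\hK_m\ov B)^\Gamma=K\ov B$. Invariant holomorphic forms on $\hL$ descend
to holomorphic forms on a smooth projective model of the quotient. So
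$H^0(\hL,\Omega^1)^\Gamma=0$. Thus $\theta$ vanishes on a dense open set,
and $\theta=0$ since $T_{\hX}/\hG_B$ is torsion free.
\end{proof}

\section{Ample classes in abelian towers}\label{towers}

In this section the ground field is any algebraically closed field of
characteristic zero. Let $V$ be a normal projective variety. A
\emph{Galois tower} over $V$ is a sequence $\cdots\to V_2\to V_1\to V$ of
finite surjective morphisms of normal varieties, each $V_n$ being Galois
over $V$. Ramification is allowed. Its group is
$\Gamma=\varprojlim\Gal(V_n/V)$. Given a prime $p$, we call the tower
\emph{$p$-divisible} if there is an ample line bundle $H$ on $V$ such
that, for every $e\ge1$, the pull-back of $H$ to some $V_n$ is divisible
by $p^e$ in $\Pic V_n$.

\begin{Thm}\label{tower}
Let $\Gamma$ be the group of a $p$-divisible Galois tower over $V$. Then
no open abelian subgroup of $\Gamma$ is topologically generated by fewer
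than $\dim V$ elements.
\end{Thm}

We deduce this from a special case.

\begin{Prop}\label{zp}
If a $p$-divisible Galois tower over $V$ has group $\Gamma\simeq\Z_p^r$,
then $\dim V\le r$.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{tower}]
Replacing $V$ by a finite cover replaces $\Gamma$ by an open subgroup and
preserves $p$-divisibility. An abelian profinite group with $r_0$
generators has an open subgroup $\Gamma'\times\Z_p^r$, where $r\le r_0$
and $\Gamma'$ has order prime to $p$. So we may assume that
$\Gamma=\Gamma'\times\Z_p^r$.

The degree $b$ of $V_n\to V_n/\Gamma'$ is prime to $p$. If $H$ is
divisible by $p^e$ on $V_n$, then by taking norms $bH$ is divisible by
$p^e$ on $V_n/\Gamma'$, and hence so is $H$. Proposition~\ref{zp} applies
to the tower $V_n/\Gamma'$ and gives $\dim V\le r_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zp}]
We use induction on $k=\dim V$, the case $k=0$ being trivial. For a point
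$x$ of the scheme $V$, let $I_x\subset D_x\subset\Gamma$ be its inertia
and decomposition groups. We first claim that
\begin{equation}\label{support}
  \operatorname{rank}I_x\ge j\ge1
  \quad\Longrightarrow\quad \dim\ov{\{x\}}\le r-j .
\end{equation}
Choose compatible points $x_n\in V_n$ over $x$. The normalizations of
their closures form a $p$-divisible Galois tower with group $D_x/I_x$.
This is a finitely generated $\Z_p$-module of rank at most $r-j$. Since
$I_x\ne0$, the point $x$ is not the generic point of $V$. Passing to a
torsion free open subgroup and using the induction hypothesis, we
get~\eqref{support}.

Now suppose that $k>r$. Fix $e\ge1$, put $\Lambda=\Z/p^e$, and identify
$\Lambda$ with the group of $p^e$-th roots of unity. We work in \'etale
cohomology. Let $h\in H^2(V,\Lambda)$ be the class of $H$, let
$\pi_n:V_n\to V$ be the projections, and set
\begin{equation*}
  \cF=\varinjlim\pi_{n*}\Lambda .
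\end{equation*}
Then $H^*(V,\cF)=\varinjlim H^*(V_n,\Lambda)$. By $p$-divisibility, cup
product with $h$ is zero on this group.

Choose a basis $\gamma_1,\dots,\gamma_r$ of $\Gamma$. Let $\cK$ be the
Koszul complex of the commuting endomorphisms $\gamma_i-1$ of $\cF$,
placed in degrees $0,\dots,r$. It has $r+1$ terms, each a finite direct
sum of copies of $\cF$. So its hypercohomology has a filtration with $r+1$
graded pieces, each annihilated by $h$, and
\begin{equation}\label{kill}
  h^{r+1}\cdot H^*(V,\cK)=0 .
\end{equation}

Next we compute the cohomology sheaves $\cH^j$ of $\cK$. The stalk of
$\cF$ at a geometric point over $x$ is the module of locally constant
functions $\Gamma/I_x\to\Lambda$. On discrete $p$-power torsion modules
the Koszul complex computes the continuous cohomology of $\Z_p^r$. By
Shapiro's lemma the stalk of $\cH^j$ is therefore $H^j(I_x,\Lambda)$,
which vanishes for $j>\operatorname{rank}I_x$.

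Thus $\cH^0=\Lambda$. For $j\ge1$, \eqref{support} shows that $\cH^j$ is a
filtered union of constructible sheaves supported in dimension at most
$r-j$. The cohomological dimension of a variety is at most twice its
dimension~\cite[VI.1.1]{Mi}, so $H^i(V,\cH^j)=0$ for $i>2(r-j)$. As $k>r$,
this covers $i=2k-1-j$ for every $j\ge1$. The cone of $\Lambda\to\cK$
therefore has no hypercohomology in degree $2k-1$, and the map
\begin{equation*}
  H^{2k}(V,\Lambda)\to H^{2k}(V,\cK)
\end{equation*}
is injective. By~\eqref{kill} it sends $h^k=h^k\cdot1$ to zero. Hence
$h^k=0$, which means that $p^e$ divides the intersection number $H^k$.
Since $e$ is arbitrary and $H$ is ample, this is a contradiction.
\end{proof}

\section{Proof of the main results}\label{proofmain}

\begin{proof}[Proof of Theorem~A$'$]
By Section~\ref{background} it suffices to show that there are no
$n$-admissible fields for large $n$. Suppose instead that they exist for
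all $n$. Let $m$, $k$ and the fields $B=B_n$, $n\ge m$, be given by
Proposition~\ref{reduction}. Take $C$ from Lemma~\ref{lower} and $n_0$
from Proposition~\ref{noether}.

Let $n\ge m+n_0$. By property~(i) and Lemma~\ref{lower}, applied to the
fields $\tau^jB_n$, we have $\deg f^{-j}\cG_{B_n}\ge-C$ for
$0\le j\le n_0$. By Proposition~\ref{noether} this holds for all $j$. So
Theorem~\ref{regular} applies, and $B_n$ belongs to the finite set of
Proposition~\ref{rigid}. We conclude that a single field $B$ equals $B_n$
for infinitely many $n$.

The restriction maps $\Gamma_{n+1}(B)\to\Gamma_n(B)$ are onto. So by
property~(ii), every $\Gamma_n(B)$ has an abelian subgroup of index at
most $J$ with at most $k-1$ generators. These subgroups form an inverse
system of nonempty finite sets. A compatible choice gives an open abelian
subgroup of $\Gamma=\varprojlim\Gamma_n(B)$ that is topologically
generated by at most $k-1$ elements.

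On the other hand, the inclusion $K\subset K\ov B$ defines a point of
$X_{\ov B}$. Its closure $L$ is a projective variety over $\ov B$, of
dimension $k$, with function field $K\ov B$. Let $V_n$ be the
normalization of $L$ in $\hK_n\ov B$. The $V_n$ form a Galois tower over
$V_0$ with group $\Gamma$.

The embedding $\tau^{-n}:K\to\hK_n\ov B$ defines a rational map
$V_n\dashrightarrow X_{\ov B}$ whose composition with $f^n$ is the natural
map $V_n\to L\subset X_{\ov B}$. It is a morphism, because $f^n$ is finite
and $V_n$ is normal. Hence the pull-back of $H$ to $V_n$ is divisible by
$q^n$. The tower is therefore $p$-divisible for any prime $p$ dividing
$q$. This contradicts Theorem~\ref{tower}.
\end{proof}

\begin{proof}[Proof of Theorem~A and Corollary~B]
If $X$ is rationally connected, then $Y$ is a point, and Theorem~A is a
special case of Theorem~A$'$. If functions $u_i$ as in Corollary~B
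existed, the field $\C(u_1,\dots,u_{N-1})$ would be $n$-admissible. We
have just excluded this for large $n$.
\end{proof}

\section{Examples}\label{examples}

Let $\EE=\C/\Z[i]$ and $\alpha=2+i$. The first two examples concern the
hypotheses of Theorem~A.

\begin{Example}
Smoothness cannot be dropped. The isogeny
$\Phi(x,y)=(\alpha x,\ov\alpha y)$ of $\EE^2$ is polarized with $q=5$;
compare the counterexamples in~\cite{LOZ}. It commutes with the diagonal
action of $\mu_4$, so it induces a polarized endomorphism $f$ of the
rational surface $X=\EE^2/\mu_4$.

The composition of $\Phi^n$ with $\EE^2\to X$ factors through $f^n$. It is
Galois with group
$(\EE[\alpha^n]\times\EE[\ov\alpha^n])\rtimes\mu_4$. As $\alpha$ and
$\ov\alpha$ are coprime, the map $(x,y)\mapsto x+y$ is injective on
$\ker\Phi^n$. It is thus equivariant for a faithful action of the Galois
group on $\EE$, and $\ed(f^n)=1$ for all $n\ge1$. The leaves here are
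elliptic curves, so it is Theorem~\ref{regular} that fails.
\end{Example}

\begin{Example}
It is not enough that $f^*H-H$ be ample. The following example is due to
Fakhruddin; see~\cite{KZ}. Every iterate of $(z,w)\mapsto(z^2,w^3)$ on
$\PP{1}\times\PP{1}$ is a cyclic covering, and so has essential dimension
one. In this tower no ample class becomes infinitely divisible.
\end{Example}

The last example shows that Theorem~A is not accessible by the fixed point
method, which bounds $\ed$ from below by the rank of an abelian subgroup
fixing a smooth point of the Galois closure.

\begin{Example}
Let $A=\{(x,y,z)\in\EE^3:\ x+y+z=0\}$, so that $A/S_3\simeq\PP{2}$.
Multiplication by $\alpha$ induces an endomorphism $f$ of $\PP{2}$. The
Galois closure of $f^n$ is $A$, with group $A[\alpha^n]\rtimes S_3$. Every
stabilizer embeds in $S_3$, so every abelian subgroup with a fixed point
is cyclic. The fixed point method thus gives only $\ed(f^n)\ge1$, whereas
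Theorem~A gives $\ed(f^n)=2$ for large $n$.
\end{Example}

\end{document}
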